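\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\avg}{\mathbb{E}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
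\newcommand{\g}{\mathbf{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[The Weyl bound for $\GL_2\times\GL_2$ up to a bounded twist]
{The Weyl bound for $\GL_2\times\GL_2$ $L$-functions at prime moduli, up to a bounded twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be cuspidal newforms, and let $\chi$ be any primitive Dirichlet character whose conductor $q$ is prime, or more generally squarefree. We prove the Weyl bound
\[
L(1/2,f\otimes g\otimes\chi\chi_d)\ll_{f,g,D,\eps}q^{2/3+\eps}
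\]
for all but $o(D)$ fundamental discriminants $|d|\leq D$, where $D$ is independent of $q$. For prime $q$ we go below the Burgess exponent $3/4$ for all but two of those discriminants that are coprime to the levels. The proof passes to a fixed abelian field in which the modulus factors, and establishes the Weyl bound over that field. The main inputs are the spectral gap for $\GL_2$ and square-root cancellation in a hypergeometric character sum.
\end{abstract}

\maketitle

\section{Introduction}

The subconvexity problem asks for a bound $O(\mathcal Q^{1/4-\delta+\eps})$ for the central value of an $L$-function of analytic conductor $\mathcal Q$. Two savings serve as benchmarks: the Burgess saving $\delta=1/16$ and the Weyl saving $\delta=1/12$. For twists of a fixed cuspidal $L$-function by a general Dirichlet character, the known approaches to the Weyl bound need a divisor of the modulus of a suitable size. Prime moduli are therefore the hardest case. In this paper we show that, for Rankin--Selberg $L$-functions, this obstruction disappears if one allows an additional twist of bounded conductor.

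Let $f$ and $g$ be cuspidal newforms, holomorphic or Maass, of levels dividing $N$ and with nebentypus characters $\omega_f$ and $\omega_g$. We identify a Dirichlet character with the primitive character inducing it. If $\chi$ has conductor $q$, then the Rankin--Selberg $L$-function $L(s,f\otimes g\otimes\chi)$ agrees with
\[
L(2s,\omega_f\omega_g\chi^2)\sum_{m\geq1}\frac{\lambda_f(m)\lambda_g(m)\chi(m)}{m^s}
\]
up to the Euler factors at the primes dividing $Nq$. Its conductor has size $q^4$, so the convexity, Burgess and Weyl exponents of $q$ are $1$, $3/4$ and $2/3$. We write $\chi_d$ for the quadratic character of a fundamental discriminant $d$, and we allow $d=1$.

\begin{theorem}\label{thm:weyl}
Let $\eps,\delta>0$, and let $D$ be sufficiently large in terms of $N$, $\eps$ and $\delta$ only. There is a constant $C=C(f,g,D,\eps)$ with the following property. For every primitive character $\chi$ of squarefree conductor $q$, the bound
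\[
|L(1/2,f\otimes g\otimes\chi\chi_d)|\leq Cq^{2/3+\eps}
\]
holds for all fundamental discriminants $|d|\leq D$, with at most $\delta D$ exceptions.
\end{theorem}

There is no average over $\chi$ or $q$ here, and the set of discriminants stays fixed as $q\to\infty$. If we ask only to pass the Burgess exponent, then almost no exceptions remain.

\begin{theorem}\label{thm:two}
Let $\eps>0$ and $D\geq1$. There is a constant $C=C(f,g,D,\eps)$ with the following property. For every primitive character $\chi$ of prime conductor $q$, the bound
\[
|L(1/2,f\otimes g\otimes\chi\chi_d)|\leq Cq^{3/4-3/128+\eps}
\]
holds for all fundamental discriminants $|d|\leq D$ coprime to $N$, with at most two exceptions.
\end{theorem}

For prime $q$, the best exponent that we know of in the literature is $27/28$, due to Ghosh \cite{Gh}. We know of no better result that allows exceptions in a bounded family of twists. Both theorems come from the following individual bound over number fields.

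\begin{theorem}\label{thm:field}
Let $F$ be a number field, and let $\pi_1,\pi_2$ be unitary cuspidal automorphic representations of $\GL_2$ over $F$. Let $\chi$ be a Hecke character of finite order and conductor $\fc\fq$, where $\fq$ is squarefree and coprime to $\fc$. Put $Q=\Nm\fq$.
\begin{enumerate}
\item If $\fa$ is a divisor of $\fq$ of norm $A$, then
\[
L(1/2,\pi_1\otimes\pi_2\otimes\chi)\ll Q^{\eps}\big(QA^{-1/2}+Q^{1/2}A^{1/4}\big).
\]
In particular, the Weyl bound $Q^{2/3+\eps}$ holds when $A\asymp Q^{2/3}$.
\item If $\fq$ is a product of two prime ideals of the same norm, then
\[
L(1/2,\pi_1\otimes\pi_2\otimes\chi)\ll Q^{3/4-3/128+\eps}.
\]
\end{enumerate}
The implied constants depend only on $F$, $\pi_1$, $\pi_2$, $\fc$ and $\eps$.
\end{theorem}

Over some fields, every squarefree rational modulus has a divisor of the right size.

\begin{corollary}\label{cor:nine}
Let $F$ be the subfield of degree $9$ of $\Q(\zeta_{63})$, and let $\pi_1,\pi_2$ be as above. For every primitive Dirichlet character $\chi$ of squarefree conductor $q$ we have the Weyl bound
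\[
L\big(1/2,\pi_1\otimes\pi_2\otimes(\chi\circ\Nm_{F/\Q})\big)\ll_{\pi_1,\pi_2,\eps}q^{6+\eps}.
\]
In particular,
\[
\prod_{\eta\bmod 63,\ \eta^3=1}|L(1/2,f\otimes g\otimes\chi\eta)|^{1/9}\ll_{f,g,\eps}q^{2/3+\eps}.
\]
\end{corollary}

\begin{remark}
The exceptional discriminants in Theorems~\ref{thm:weyl} and~\ref{thm:two} may depend on $\chi$. Thus we do not prove the Weyl bound for a prescribed discriminant such as $d=1$. The exceptions still satisfy the bound $O(q^{3/4+\eps})$, by Theorem~\ref{thm:field} with $F=\Q$ and $\fa=\fq$.
\end{remark}

\begin{remark}
The conductor is assumed to be squarefree because our local estimate, Lemma~\ref{lem:local}, is proved over finite fields. We do not treat high prime powers.
\end{remark}

\subsection{A brief history}
Subconvexity for $L(1/2,f\otimes g\otimes\chi)$ follows from the work of Harcos and Michel \cite{HM} and of Michel and Venkatesh \cite{MV}. The recent explicit bound of Humphries and Yang \cite{HY} gives the exponent $31/32$ for all moduli and over all number fields. More is known when the modulus factors. For $q=p^n$ with $n$ large, Sun \cite{S} obtained the exponent $15/16$ and Zhu \cite{Z} obtained $9/10$. Both use a divisor $p^r$ of $q$ to lower the conductor in the delta method. The role of this divisor in \cite{Z} was our starting point.

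At the archimedean place one can always split the conductor. Bernstein and Reznikov \cite{BR} proved a subconvex bound for triple products in the spectral aspect. Blomer, Jana and Nelson \cite{BJN} improved it to Weyl strength, and in particular they showed that $L(1/2+it,f\otimes g)\ll(1+|t|)^{2/3+\eps}$. Miao and Zhang \cite{MZ} gave an analogue for triple products of cubic level.

The picture in lower degree is similar. For Dirichlet $L$-functions, Heath-Brown \cite{HB} reached the Weyl bound when $q$ has a divisor near $q^{1/3}$. The case of prime $q$ was settled four decades later by Petrow and Young \cite{PY}. For $\GL_2$ twists the Weyl bound is known for high prime powers \cite{BM}, and in a hybrid range where the level and the modulus are coprime and of the same size \cite{Kh}. For general characters one has the Burgess bound \cite{BH,Y}.

\subsection{Principle of the proof}
Suppose that $q$ is a prime which splits as $\fp_1\fp_2\fp_3$ in a fixed cyclic cubic field $F$. By base change, a product of three twists of $L(s,f\otimes g\otimes\chi)$ is a single Rankin--Selberg $L$-function over $F$. Its modulus has the divisor $\fa=\fp_1\fp_2$, so Theorem~\ref{thm:field} shows that the three twists cannot all violate the Weyl bound. Multiquadratic fields give similar constraints on quadratic twists, and a combinatorial lemma then yields Theorem~\ref{thm:weyl}.

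To prove Theorem~\ref{thm:field}, we evaluate two fixed cusp forms at the $\fq$-Hecke neighbours of a variable point. This gives two bounded functions $v,w$ on the projective line modulo $\fq$. The Rankin--Selberg integral and Bessel's inequality show that
\[
|L(1/2,\pi_1\otimes\pi_2\otimes\chi)|^2\ll Q^{2+\eps}\int\avg_z|\langle U_zv,w\rangle|^2+Q^\eps.
\]
Here $U_\infty$ is the normalized additive convolution with $\chi$, and the $U_z$ are its conjugates. We then regroup the four factors, pairing $v$ with $\bar v$ and $w$ with $\bar w$. These two steps follow Bernstein and Reznikov \cite{BR}, Venkatesh \cite{V}, and Michel and Venkatesh \cite{MV}.

Write $\fq=\fa\fb$. At the primes dividing $\fb$ we discard the operators $U_z$ by positivity. This plays the part of the spectral window of length $T^{1/3}$ in \cite{BR,BJN}. At a prime $\fp\mid\fa$ we show that the map $\rho\mapsto\avg_zU_z\rho U_z^*$ has norm $O(\Nm\fp^{-1/2})$ after a main term is removed. Related rearrangements appear in \cite{Mo} and \cite{DLS}. What remains is the correlation matrix of $v$ along $\fb$. By the spectral gap its squared Hilbert--Schmidt norm is about $1/\Nm\fb$ on average when $A\geq Q^{2/3}$, which is the least possible order. The integral is therefore bounded by
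\[
\frac1A+\frac1{A^{1/2}}\cdot\frac{A}{Q},
\]
and the two terms balance at $A=Q^{2/3}$. The spectral gap is the step that needs $F$ to be a field. It fails for $\Q\times\Q\times\Q$, and this is why we cannot take the three twists to be equal.

\section{Preliminaries and notation}

\subsection{Notation}
Let $F$ be a number field with adele ring $\A$ and standard additive character $\psi$. Let $G=\GL_2$, with centre $Z$, upper triangular subgroup $B$ and standard maximal compact subgroup $K=\prod_vK_v$ of $G(\A)$. We put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad X=Z(\A)G(F)\backslash G(\A).
\]
The space $X$ and all compact groups carry probability measures. The average over a finite set is denoted by $\mathbb E$. Inner products are linear in the first variable. On operators we use the Hilbert--Schmidt product $\langle\rho,\rho'\rangle=\tr(\rho\rho'^*)$ and its norm $\|\cdot\|_{\rm HS}$.

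Let $S$ be a finite set of places that contains the archimedean places, the places dividing $2$ or the different of $F$, and the places at which $\pi_1$ or $\pi_2$ is ramified. For a prime $\fp$ we fix a uniformizer $\varpi_\fp$, and we write $k_\fp$ for the residue field. In local computations $p$ denotes $\Nm\fp$, which need not be prime. The value of $\eps$ may change from line to line. We often use that $c^{\#\{\fp\mid\fn\}}\ll_{c,\eps}\Nm\fn^\eps$ for any constant $c$.

\subsection{Hecke operators and the spectral gap}
For $\fn=\prod\fp^{r_\fp}$ coprime to $S$, put $a_\fn=\prod a(\varpi_\fp^{r_\fp})$, $K_\fn=\prod_{\fp\mid\fn}K_\fp$ and
\[
R_\fn\varphi(\g)=\int_{K_\fn}\varphi(\g\kappa a_\fn)\dd\kappa .
\]
On a spherical vector with Satake parameters $\alpha,\beta$, the operators $R_\fp$ and $R_{\fp^2}$ have the eigenvalues
\begin{equation}\label{eq:satake}
\frac{p^{1/2}(\alpha+\beta)}{p+1}\qquad\text{and}\qquad\frac{p(\alpha^2+\alpha\beta+\beta^2)-\alpha\beta}{p(p+1)}.
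\end{equation}
Let $\pi$ be unitary cuspidal and unramified outside $S$. We write $\Xi_\pi(\fn)\leq1$ for the absolute value of the eigenvalue of $R_\fn$ on $\pi$. This is a multiplicative function. By Blomer and Brumley \cite{BB}, the exponent $\theta=7/64$ is admissible towards the Ramanujan conjecture at every place. Together with Rankin--Selberg theory, this gives
\begin{equation}\label{eq:Xi}
\Xi_\pi(\fp^r)\ll_r p^{r(\theta-1/2)},\qquad\sum_{\Nm\fp\leq Y}\Nm\fp\;\Xi_\pi(\fp)^2\ll_{\pi,\eps}Y^{1+\eps}.
\end{equation}
Since $2\theta<1/2$, each finite Euler factor of a Rankin--Selberg $L$-function is bounded above and below at $s=1/2$. We may therefore insert or remove a bounded number of them.

\begin{lemma}\label{lem:gap}
Let $\varphi\in\pi$ be a smooth vector fixed by $K_v$ for all $v\notin S$. Let $\fd$ be squarefree and coprime to $S$. Suppose that $h,h'\in G(\A)$ are trivial at the places in $S$ and at the primes dividing $\fd$, and that $h^{-1}h'\in Z(\A)Ka_\fn K$. Then the function $H(\g)=\varphi(\g h)\overline{\varphi(\g h')}$ satisfies
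\[
\|R_\fd H\|_{L^2(X)}\ll_{\varphi,S,\eps}\Xi_\pi(\fn)+\Nm\fd^{\theta-1/2+\eps}.
\]
\end{lemma}

\begin{proof}
Write $H=H_0+\sum_\eta c_\eta\,\eta\circ\det$, where $\eta$ runs over the Hecke characters with $\eta^2=1$ and $H_0$ is orthogonal to all $\eta\circ\det$. The function $H_0$ is $K_\fd$-invariant and lies in the cuspidal and continuous spectrum. Hence
\[
\|R_\fd H_0\|\leq\|H\|\prod_{\fp\mid\fd}2p^{\theta-1/2},\qquad\text{and}\qquad\|H\|\leq\|\varphi\|_\infty^2 .
\]

For $v\notin S$, the function $H$ is right invariant under $h_vK_vh_v^{-1}\cap h_v'K_vh_v'^{-1}$. By the Cartan decomposition, the determinant maps this group onto the units. So $c_\eta=0$ unless $\eta$ is unramified outside $S$, which leaves finitely many $\eta$. For these,
\[
|c_\eta|=\Big|\int_X\eta(\det\g)\varphi(\g)\,\overline{\varphi(\g h^{-1}h')}\dd\g\Big|.
\]
The function $\eta(\det\g)\varphi(\g)$ is spherical outside $S$, so we may replace $\varphi(\g h^{-1}h')$ by $R_\fn\varphi(\g)$. Thus $|c_\eta|\leq\Xi_\pi(\fn)\|\varphi\|^2$.
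\end{proof}

\subsection{Eisenstein series}
Let $\omega$ and $\chi$ be unitary Hecke characters, and define a character of $B(\A)$ by $\mu(zn(x)a(y))=\omega(z)^{-1}\chi(y)$. Let $\Phi$ be a $K$-finite function on $K$ with $\Phi(b\kappa)=\mu(b)\Phi(\kappa)$ for $b\in B(\A)\cap K$. Put
\[
\Phi_s(zn(x)a(y)\kappa)=\omega(z)^{-1}\chi(y)|y|^s\Phi(\kappa),\qquad E_s(\g)=\sum_{\gamma\in B(F)\backslash G(F)}\Phi_s(\gamma\g).
\]
The series continues meromorphically and is regular on $\mathrm{Re}(s)=1/2$. Let $\Psi$ be a smooth, rapidly decreasing function on $G(F)\backslash G(\A)$ with central character $\omega$. The Plancherel formula (see \cite{GJ} or \cite[\S2.2]{MV}) implies Bessel's inequality
\begin{equation}\label{eq:bessel}
\int_{\mathbb R}\Big|\int_X\Psi E_{1/2+it}\Big|^2\dd t\ll_F\|\Phi\|_{L^2(K)}^2\|\Psi\|_{L^2(X)}^2 .
\end{equation}

\subsection{Base change}\label{sec:bc}
Let $\pi$ be a unitary cuspidal representation of $\GL_2$ over a number field. Its base change to a cyclic extension of prime degree exists, and is cuspidal unless the extension is quadratic and $\pi$ is isomorphic to its twist by the corresponding character \cite{L}. The exception cannot occur if the extension ramifies at a finite place where $\pi$ is unramified.

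Now let $F/\Q$ be abelian, and let $\widehat F$ be the group of Dirichlet characters attached to it. Suppose that the base changes $\pi_1,\pi_2$ of $f,g$ to $F$ are cuspidal. For a Dirichlet character $\chi'$ we have
\begin{equation}\label{eq:factor}
L\big(s,\pi_1\otimes\pi_2\otimes(\chi'\circ\Nm_{F/\Q})\big)=\prod_{\eta\in\widehat F}L(s,f\otimes g\otimes\chi'\eta).
\end{equation}
We need this identity only away from the primes dividing $N$ or the discriminant $\Delta_F$, where it follows by comparing Satake parameters.

We shall take $\chi'=\chi\chi_d$ with $\chi$ of squarefree conductor $q$. The character $\chi'\circ\Nm_{F/\Q}$ then has conductor $\fc\fq$, where $\fq$ is generated by the product of the primes that divide $q$ but not $d\Delta_F$. Indeed, these primes are unramified in $F$, and the norm is surjective on residue fields. The ideal $\fc$ is coprime to $\fq$ and lies in a finite set depending only on $F$ and $d$. The ideal $\fq$ is squarefree and $\Nm\fq\leq q^{[F:\Q]}$.

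\section{The set-up}

We now begin the proof of Theorem~\ref{thm:field}. We add the prime factors of $\fc$ to $S$, and we move the prime factors of $\fq$ that lie in $S$ into $\fc$. This changes $Q$ and $A$ by bounded factors, and makes $\fq$ coprime to $S$. There are only finitely many characters of finite order and bounded conductor, so we may assume that $Q$ is large. Let $\omega$ be the product of the central characters of $\pi_1$ and $\pi_2$.

\subsection{The test function}\label{sec:test}
Choose pure tensors $\varphi_1\in\pi_1$ and $\varphi_2\in\widetilde\pi_2$, so that $\overline{\varphi_2}\in\pi_2$. Their local $\psi$-Whittaker functions $W_{i,v}$ are specified as follows.
\begin{itemize}
\item For $v\notin S$, the function $W_{i,v}$ is spherical and $W_{i,v}(1)=1$.
\item For finite $v\in S$, the function $y\mapsto W_{i,v}(a(y))$ is the indicator of the group of units congruent to $1$ modulo $\fc$.
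\item For archimedean $v$, it is a nonzero, nonnegative smooth function with support in a small neighbourhood of $1$, the same for $i=1,2$.
\end{itemize}
These are bounded functions that depend on $\fc$ but not otherwise on $\chi$.

For $\fp\mid\fq$, let $\cH_\fp$ be the space of functions on $\PP^1(k_\fp)$, with the inner product of the uniform probability measure. The group $K_\fp$ acts on it through $\PGL_2(k_\fp)$ by $\sigma(\gamma)v(x)=v(\gamma^{-1}x)$. The restriction of $\chi_\fp$ to the units defines a nontrivial character $\xi$ of $k_\fp^\times$, and we set $\xi(0)=0$. Define an operator on $\cH_\fp$ by
\begin{equation}\label{eq:U}
U_\fp v(y)=p^{-1/2}\sum_{x\in k_\fp}\xi(x-y)v(x)\quad(y\in k_\fp),\qquad U_\fp v(\infty)=0 .
\end{equation}
For $\fd\mid\fq$ put $\PP_\fd=\prod_{\fp\mid\fd}\PP^1(k_\fp)$ and $\cH_\fd=\bigotimes_{\fp\mid\fd}\cH_\fp$. Let $U=\bigotimes_{\fp\mid\fq}U_\fp$.

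For $x\in\PP_\fq$, choose $\kappa_x\in K_\fq$ with $\kappa_x\cdot0=x$. The coset $\kappa_xa_\fq K_\fq$ depends only on $x$. We may therefore define vectors in $\cH_\fq$ by
\[
v_\g(x)=\varphi_1(\g\kappa_xa_\fq),\qquad w_\g(x)=\varphi_2(\g\kappa_xa_\fq).
\]
They satisfy
\begin{equation}\label{eq:equiv}
v_{\g\kappa}=\sigma(\kappa)^{-1}v_\g,\qquad w_{\g\kappa}=\sigma(\kappa)^{-1}w_\g\qquad(\kappa\in K_\fq).
\end{equation}
Our test function is
\[
\Psi(\g)=\langle Uv_\g,w_\g\rangle .
\]
It is a finite sum of products of two cusp forms, and it has central character $\omega$.

For part (2) of the theorem we also use the amplifier of Duke, Friedlander and Iwaniec \cite{DFI}. Let $Q^{1/100}\leq Y\leq Q$, and let $\mathfrak L$ be the set of primes $\fl\nmid\fq$ outside $S$ with $Y<\Nm\fl\leq2Y$. Then $|\mathfrak L|\gg Y^{1-\eps}$. An \emph{amplifier of length $Y$} is an operator
\begin{equation}\label{eq:amp}
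\cA=\avg_{\fl\in\mathfrak L}c_\fl\,\Nm\fl^{r_\fl/2}R_{\fl^{r_\fl}},\qquad|c_\fl|=1,\quad r_\fl\in\{1,2\}.
\end{equation}

\begin{proposition}\label{prop:lower}
The bound
\[
|L(1/2,\pi_1\otimes\pi_2\otimes\chi)|^2\ll Q^{\eps}\big(Q^2\|\cA\Psi\|^2+1\big)
\]
holds when $\cA$ is the identity. For each $Y$, it also holds for some amplifier $\cA$ of length $Y$.
\end{proposition}

\begin{proposition}\label{prop:upper}
For every $\fa\mid\fq$ we have
\[
\|\Psi\|^2\ll Q^\eps\big(A^{-1}+A^{1/2}Q^{-1}\big).
\]
If $\fa$ is prime and $Q=A^2$, then every amplifier of length $Y$ satisfies
\[
\|\cA\Psi\|^2\ll Q^\eps A^{-1}\big(Y^{-1}+Y^2A^{2\theta-1/2}\big).
\]
\end{proposition}

The first bound gives Theorem~\ref{thm:field}(1). In the second we take $Y=A^{(1-4\theta)/6}=A^{3/32}$. The square of the central value is then $O(A^{3-3/32+\eps})$, which is Theorem~\ref{thm:field}(2). We prove Proposition~\ref{prop:lower} next, and Proposition~\ref{prop:upper} in Sections~\ref{sec:cauchy} and~\ref{sec:end}.

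\subsection{Applying the Rankin--Selberg method}
The constant term of $\Psi$ is $\sum_{\alpha\in F^\times}W(a(\alpha)\g)$, where $W=\prod_vW_v$. For $v\nmid\fq$ we have $W_v=W_{1,v}\overline{W_{2,v}}$, and for $\fp\mid\fq$ we have
\[
W_\fp(\g)=\frac{p^{-1/2}}{p+1}\sum_{x,x'\in k_\fp}\xi(x-x')\,W_{1,\fp}\big(\g n(x)a(\varpi_\fp)\big)\overline{W_{2,\fp}\big(\g n(x')a(\varpi_\fp)\big)}.
\]
For $\Phi=\prod_v\Phi_v$ and $\mathrm{Re}(s)$ large, unfolding gives
\[
\int_X\Psi E_s=c_F\prod_vJ_v(s),\qquad J_v(s)=\int_{K_v}\int_{F_v^\times}W_v(a(y)\kappa)\chi_v(y)|y|^{s-1}\Phi_v(\kappa)\dd^\times y\dd\kappa,
\]
with a constant $c_F>0$. We choose $\Phi_v$ place by place.

If $v\notin S$ and $v\nmid\fq$, we take $\Phi_v=1$. The standard computation gives
\[
J_v(s)=L_v(s,\pi_1\otimes\pi_2\otimes\chi)/L_v(2s,\omega\chi^2).
\]

If $v\in S$, the inner integral converges absolutely for $\mathrm{Re}(s)>2\theta$ and is continuous in $(\kappa,s)$ there. By our choice of $W_{i,v}$, its real part is bounded below by a positive constant when $\kappa$ is near $1$ and $s=1/2+it$ with $|t|\leq1$. This is uniform in $\chi$, since there are at most two choices for $\chi_v$ at an archimedean place. Let $\beta_v$ be a fixed $K_v$-finite function that is close in $L^2(K_v)$ to a probability density supported near $1$. Put
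\[
\Phi_v(\kappa)=\int_{B(F_v)\cap K_v}\mu(b)^{-1}\beta_v(b\kappa)\dd b .
\]
The inner integral transforms by $\mu^{-1}$ under $B(F_v)\cap K_v$, so $J_v(s)$ is unchanged if we replace $\Phi_v$ by $\beta_v$. Hence $\|\Phi_v\|\ll1$ and $|J_v(1/2+it)|\gg1$ for $|t|\leq1$.

If $\fp\mid\fq$, let $K(\fp)$ be the principal congruence subgroup, which fixes $W_\fp$. We set $\Phi_\fp(b\kappa)=\mu(b)$ for $b\in B(F_\fp)\cap K_\fp$ and $\kappa\in K(\fp)$, and we set $\Phi_\fp=0$ elsewhere. The support has measure $1/(p+1)$. We have
\[
W_\fp(a(y))=\frac{p^{1/2}}{p+1}\,W_{1,\fp}(a(y\varpi_\fp))\overline{W_{2,\fp}(a(y\varpi_\fp))}\sum_{u\in k_\fp}\xi(u)\psi_\fp(uy).
\]
The Whittaker functions vanish for $|y|>p$, and the Gauss sum vanishes for $|y|\leq1$. For $|y|=p$, the product of the Gauss sum with $\chi_\fp(y)$ is a constant of modulus $p^{1/2}$. Therefore
\[
|J_\fp(1/2+it)|=\frac{p^{1/2}}{(p+1)^2},\qquad\|\Phi_\fp\|^2=\frac1{p+1}.
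\]

Let $\Lambda(t)$ be the value of $L(1/2+it,\pi_1\otimes\pi_2\otimes\chi)$ with the Euler factors in $S$ removed. The Euler factors at $\fp\mid\fq$ are equal to $1$. For $|t|\leq1$, the partial Hecke $L$-function of $\omega\chi^2$ at $1+2it$ is $O(Q^\eps(1+|t-t_0|^{-1}))$ for some real $t_0$, which accounts for a possible pole. By analytic continuation we obtain
\begin{equation}\label{eq:period}
\Big|\int_X\Psi E_{1/2+it}\Big|\gg Q^{-3/2-\eps}\min(1,|t-t_0|)\,|\Lambda(t)|\quad(|t|\leq1),\qquad\|\Phi\|^2\ll Q^{-1}.
\end{equation}

\subsection{Passing to the central point}
Put $\tau=Q^{-\eps}$. We first choose the amplifier. At $\fl\in\mathfrak L$, the Satake parameters $\alpha,\beta$ of $E_{1/2}$ have modulus $1$. Either $|\alpha+\beta|\geq1/2$, or $|\alpha^2+\alpha\beta+\beta^2|\geq3/4$. By \eqref{eq:satake} we can choose $r_\fl\in\{1,2\}$ so that the eigenvalue of $\Nm\fl^{r_\fl/2}R_{\fl^{r_\fl}}$ on $E_{1/2}$ has modulus at least $1/3$. The eigenvalue on $E_{1/2+it}$ differs from it by $O(|t|\log Q)$. Moving a Hecke operator from $\Psi$ to $E_s$ in the integral introduces only a value of $\omega$. For suitable $c_\fl$ we thus have
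\[
\Big|\int_X(\cA\Psi)E_{1/2+it}\Big|\geq\frac14\Big|\int_X\Psi E_{1/2+it}\Big|\qquad(|t|\leq\tau).
\]
This also holds when $\cA$ is the identity.

One of the intervals $[\tau/2,\tau]$ and $[-\tau,-\tau/2]$ has distance at least $\tau/2$ from $t_0$. Call it $\mathcal I$. By \eqref{eq:bessel} and \eqref{eq:period},
\[
\int_{\mathcal I}|\Lambda(t)|^2\dd t\ll\tau^{-2}Q^{2+\eps}\|\cA\Psi\|^2 .
\]
By the convexity bound, $\Lambda$ is holomorphic and of size $Q^{O(1)}$ in a fixed disc about $0$. On $[-\tau,\tau]$ it therefore differs by $O(1)$ from a Taylor polynomial $\Lambda_0$ of degree $O_\eps(1)$. All norms on polynomials of bounded degree are equivalent, so after rescaling we get $|\Lambda_0(0)|^2\ll_\eps\tau^{-1}\int_{\mathcal I}|\Lambda_0|^2$. Hence
\[
|\Lambda(0)|^2\ll\tau^{-3}Q^{2+\eps}\|\cA\Psi\|^2+1,
\]
which proves Proposition~\ref{prop:lower}.

\section{Cauchy and regrouping}\label{sec:cauchy}

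Fix $\fp\mid\fq$ for a moment. Conjugation by an affine map multiplies $U_\fp$ by a value of $\xi$. So for $z\in\PP^1(k_\fp)$ the operator
\[
U_z=\sigma(\gamma)U_\fp\,\sigma(\gamma)^{-1},\qquad\gamma\infty=z,
\]
is well defined up to a scalar of modulus $1$. We define three operators on the Hilbert space $\End(\cH_\fp)$ by
\[
\langle P_\fp\rho,\rho'\rangle=\avg_z\tr(U_z\rho)\overline{\tr(U_z\rho')},\qquad
\cT_\fp\rho=\avg_zU_z\rho U_z^*,\qquad
\cT_\fp^0\rho=\frac{\tr\rho}{p+1}\,\mathrm{Id}.
\]
The following lemma contains all the local information that we need. It is proved in Section~\ref{sec:char}.

\begin{lemma}\label{lem:local}
For every nontrivial character $\xi$ of a finite field of odd order $p$, the following hold.
\begin{enumerate}
\item We have $0\leq P_\fp\leq2$.
\item The operator $\cT_\fp^1=\cT_\fp-\cT_\fp^0$ has norm $O(p^{-1/2})$, with an absolute implied constant.
\end{enumerate}
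\end{lemma}

For $\fd\mid\fq$, we write $P_\fd$, $\cT_\fd$ and $\cT_\fd^1$ for the tensor products over $\fp\mid\fd$. For $v,v'\in\cH_\fq$, let $[v,v']$ be the rank one operator $u\mapsto\langle u,v'\rangle v$. Let $\rho_\fd(v,v')\in\End(\cH_\fd)$ be its partial trace over $\cH_{\fq/\fd}$. With respect to the probability measure on $\PP_\fd$, this operator has the kernel
\begin{equation}\label{eq:kernel}
(x,x')\longmapsto\avg_{y\in\PP_{\fq/\fd}}v(x,y)\overline{v'(x',y)}.
\end{equation}

Put $V(\g)=[v_\g,w_\g]$. Let $\cA$ be the identity or an amplifier, acting on $V$ in the variable $\g$. Then $\cA\Psi(\g)=\tr(U\,\cA V(\g))$. The operator $\cA$ commutes with $K_\fq$, so \eqref{eq:equiv} gives
\[
\int_{K_\fq}|\cA\Psi(\g\kappa)|^2\dd\kappa=\langle P_\fq\,\cA V(\g),\cA V(\g)\rangle .
\]
Write $\fq=\fa\fb$. We integrate over $X$ and use Lemma~\ref{lem:local}(1) at the primes dividing $\fb$. This gives
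\begin{equation}\label{eq:drop}
\|\cA\Psi\|^2\ll Q^\eps\int_X\big\langle(P_\fa\otimes1)\cA V(\g),\cA V(\g)\big\rangle\dd\g .
\end{equation}
After the amplifier is opened, we are left with the integrals
\[
I(\fn)=\int_X\big\langle(P_\fa\otimes1)V(\g a_\fn),V(\g)\big\rangle\dd\g,
\]
where $\fn$ is coprime to $\fq$ and to $S$.

We now regroup the four vectors. Fix an orthonormal basis $(e_i)$ of $\cH_\fb$, and expand $v=\sum_iv_i\otimes e_i$ with $v_i\in\cH_\fa$. Do the same for $v',w,w'$. Then $\rho_\fa(v,v')=\sum_i[v_i,v_i']$. For $z\in\PP_\fa$, let $U_z$ be the tensor product of the local operators. We find that
\begin{align*}
\big\langle(P_\fa\otimes1)[v,w],[v',w']\big\rangle
&=\avg_{z\in\PP_\fa}\sum_{i,j}\langle U_zv_i,w_j\rangle\overline{\langle U_zv_i',w_j'\rangle}\\
&=\big\langle\cT_\fa\,\rho_\fa(v,v'),\rho_\fa(w,w')\big\rangle .
\end{align*}
Substituting $\cT_\fp=\cT_\fp^0+\cT_\fp^1$ at each $\fp\mid\fa$ turns the last expression into
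\[
\sum_{\fd\mid\fa}\Big(\prod_{\fp\mid\fa/\fd}\frac1{p+1}\Big)\big\langle\cT_\fd^1\rho_\fd(v,v'),\rho_\fd(w,w')\big\rangle .
\]
By Lemma~\ref{lem:local}(2) and the Cauchy--Schwarz inequality, we arrive at
\begin{equation}\label{eq:In}
I(\fn)\ll\frac{Q^\eps}{A}\sum_{\fd\mid\fa}\Nm\fd^{1/2}M_1(\fd,\fn)^{1/2}M_2(\fd,\fn)^{1/2},
\end{equation}
where
\[
M_1(\fd,\fn)=\int_X\|\rho_\fd(v_{\g a_\fn},v_\g)\|_{\rm HS}^2\dd\g
\]
and $M_2$ is defined in the same way with $w$ in place of $v$.

\subsection{Estimation of the integral}

\begin{lemma}\label{lem:M}
For $i=1,2$ and $\fd\mid\fq$ we have, uniformly in $\fn$,
\[
M_i(\fd,\fn)\ll Q^\eps\Big(\Nm\fd^{2\theta-1}+\frac{\Nm\fd}{Q}\Big).
\]
For the trivial divisor we also have $M_i(1,\fn)^{1/2}\ll\Xi_{\pi_i}(\fn)+Q^{\theta-1/2+\eps}$.
\end{lemma}

\begin{proof}
It suffices to treat $i=1$, since $\Xi_{\widetilde\pi_2}=\Xi_{\pi_2}$. For $\fd=1$, the partial trace is the scalar $\langle v_{\g a_\fn},v_\g\rangle=R_\fq H(\g)$ with $H(\g)=\varphi_1(\g a_\fn)\overline{\varphi_1(\g)}$. The last assertion is therefore a case of Lemma~\ref{lem:gap}.

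For general $\fd$, put $\fe=\fq/\fd$. We open the square of \eqref{eq:kernel} and carry out the averages over $\PP_\fd$ first. This gives
\[
\|\rho_\fd(v_{\g a_\fn},v_\g)\|_{\rm HS}^2=\avg_{y,y'\in\PP_\fe}\Gamma_{y,y'}(\g a_\fn)\overline{\Gamma_{y,y'}(\g)},\qquad
\Gamma_{y,y'}(\g)=\avg_{x\in\PP_\fd}v_\g(x,y)\overline{v_\g(x,y')}.
\]
The measure on $X$ is invariant, so Cauchy--Schwarz gives $M_1(\fd,\fn)\leq\avg_{y,y'}\|\Gamma_{y,y'}\|^2$. Now
\[
\Gamma_{y,y'}=R_\fd H,\qquad H(\g)=\varphi_1(\g\kappa_ya_\fe)\overline{\varphi_1(\g\kappa_{y'}a_\fe)},
\]
where $\kappa_y,\kappa_{y'}\in K_\fe$. Let $\mathfrak m$ be the product of the primes $\fp\mid\fe$ at which $y$ and $y'$ differ. Then $(\kappa_ya_\fe)^{-1}\kappa_{y'}a_\fe\in Z(\A)Ka_{\mathfrak m^2}K$, and Lemma~\ref{lem:gap} gives
\[
\|\Gamma_{y,y'}\|^2\ll\Xi_{\pi_1}(\mathfrak m^2)^2+\Nm\fd^{2\theta-1+\eps}.
\]
Finally, by \eqref{eq:Xi} and $\theta\leq1/4$,
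\[
\avg_{y,y'}\Xi_{\pi_1}(\mathfrak m^2)^2\leq\prod_{\fp\mid\fe}\Big(\frac1{p+1}+O(p^{4\theta-2})\Big)\ll\Nm\fe^{-1+\eps}.
\]
Since $\Nm\fe=Q/\Nm\fd$, the lemma follows.
\end{proof}

\begin{remark}
The kernel \eqref{eq:kernel} is itself a Hecke average over $\fe$. Applying the spectral gap to it directly would lose a factor $\Nm\fe^{2\theta}$. Exchanging the two averages moves this loss to $\fd$, where there is room for it. This is why the exponent $2/3$ does not depend on $\theta$.
\end{remark}

\subsection{Evaluation of the character sum}\label{sec:char}
In this subsection $k$ is a finite field of odd order $p$, and $\xi$ is a nontrivial character of $k^\times$. All implied constants are absolute. Let $E$ be either $k\times k$ or the quadratic extension of $k$, with norm $\Nm_E$, and put $T=E^\times/k^\times$. For $\alpha\in E^\times$ define
\[
\mathcal S(\alpha)=\sum_{u\in k^\times}\xi\Big(\frac{\Nm_E(\alpha-u)}{u}\Big).
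\]
The value $|\mathcal S(\alpha)|$ depends only on the class of $\alpha$ in $T$. The rational function has a simple pole at $u=0$, so Weil's bound gives $\mathcal S(\alpha)\ll p^{1/2}$.

\begin{lemma}\label{lem:sum}
For every character $\nu$ of $T$,
\[
\sum_{\alpha\in T}\nu(\alpha)\Big(\frac{|\mathcal S(\alpha)|^2}{p}-1\Big)\ll p^{1/2}.
\]
\end{lemma}

\begin{proof}
For $e\in k^\times$, let $C_e$ be the conic $\Nm_E\alpha=e$. If $e_0$ is a nonsquare, then each class in $T$ has exactly two representatives in $C_1(k)\cup C_{e_0}(k)$. It is thus enough to bound the sum over $C_e(k)$. Let $C_e'$ be the complement in $C_e$ of the two geometric points at which $\alpha$ is a scalar. These points contribute $O(1)$.

Consider the $\ell$-adic Kummer sheaf $\cL_\xi(\Nm_E(\alpha-u)/u)$, extended by zero to $C_e'\times\mathbb G_m$. Let $\cF$ be its first direct image with compact supports on $C_e'$. On each fibre the sheaf is lisse away from four points of $\PP^1$, and it has nontrivial tame monodromy at all four. Hence the other direct images vanish, $\cF$ is pointwise pure of weight $1$, and its trace function is $-\mathcal S(\alpha)$.

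Over $\bar k$ we may write $\alpha=(x_1,x_2)$ with $x_1x_2=e$. The coordinate $x_1$ identifies $C_e$ with $\mathbb G_m$. Put $x=x_1/x_2=x_1^2/e$. The substitution $u\mapsto x_2u$ transforms $\Nm_E(\alpha-u)/u$ into $-x_2(1-u)(1-x/u)$. So there is a geometric isomorphism
\[
\cF\simeq\cL_\xi(x_2)\otimes[x_1\mapsto x_1^2/e]^*\mathcal G,
\]
where $\mathcal G[1]$ is the multiplicative convolution, with compact supports, of $\cL_\xi(1-x)[1]$ with itself. Geometrically, $\mathcal G$ is the hypergeometric sheaf of type $(2,2)$ with characters $(1,1)$ at $0$ and $(\xi,\xi)$ at $\infty$. These two lists are disjoint. By Katz \cite[Theorem~8.4.2]{Ka}, the sheaf $\mathcal G$ is lisse of rank $2$ on $\mathbb G_m\setminus\{1\}$, tame and geometrically irreducible. Moreover, its local monodromy at $0$ is a single unipotent Jordan block.

It follows that $\cF$ is lisse and tame of rank $2$, and that its monodromy at $x_1=0$ is a character times a unipotent Jordan block of size $2$. The restriction of an irreducible representation to a subgroup of index $2$ is semisimple, so $\cF$ is geometrically semisimple. The Jordan block prevents it from being a sum of two sheaves of rank one. Hence $\cF$ is geometrically irreducible. By purity, the trace function of $\cF\otimes\cF^\vee$ is $|\mathcal S(\alpha)|^2/p$.

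By Hilbert's Theorem~90, the image of $C_e(k)$ in $T$ is a coset of the subgroup of squares. Suppose first that $\nu^2=1$. Then $\nu$ is constant on $C_e(k)$, and we let $\mathcal M$ be the trace zero part of $\cF\otimes\cF^\vee$. By Schur's lemma, $\mathcal M$ has no geometric coinvariants.

Suppose next that $\nu^2\neq1$. Then $\nu$ has sum zero on $C_e(k)$. Let $\cL_\nu$ be the restriction to $C_e$ of the rank one sheaf on $\mathrm{Res}_{E/k}\mathbb G_m$ attached to $\nu$ by the Lang isogeny. It is lisse and tame. Its trace function is not constant, so it is geometrically nontrivial, and hence has nontrivial monodromy at $x_1=0$. Comparing monodromy at this point shows that $\cF\otimes\cL_\nu$ and $\cF$ are not geometrically isomorphic. Therefore $\mathcal M=\cF\otimes\cF^\vee\otimes\cL_\nu$ has no geometric coinvariants.

In both cases $\mathcal M$ is lisse, tame, pure of weight $0$ and of rank at most $4$. The curve $C_e'$ is geometrically $\PP^1$ minus four points. Thus $H_c^0=H_c^2=0$, and $\dim H_c^1\leq8$ by the Euler--Poincar\'e formula. By the trace formula and Deligne's theorem \cite{De}, the sum of the trace function of $\mathcal M$ over $C_e'(k)$ has modulus at most $8p^{1/2}$. This proves the lemma.
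\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We drop the subscript $\fp$, so that $U=U_\infty$ is the operator \eqref{eq:U}. Additive characters of $k$ diagonalize $U$, and the evaluation of Gauss sums shows that $UU^*=U^*U$ is the orthogonal projection onto the functions of mean zero that vanish at $\infty$. This space has dimension $p-1$.

(1) Positivity is clear. The norm of $(p+1)P$ equals the norm of the Gram matrix of the operators $U_z$. The diagonal entries of this matrix are $p-1$. Since $\PGL_2(k)$ is doubly transitive on $\PP^1(k)$, each of the other entries has modulus
\[
\frac1p\Big|\sum_{x,y\in k^\times}\xi\Big(\frac1x-\frac1y\Big)\bar\xi(x-y)\Big|=\frac1p\Big|\sum_{\substack{x,y\in k^\times\\x\neq y}}\bar\xi(xy)\Big|=\frac1p\Big|\sum_{x\in k^\times}\bar\xi(x)^2\Big|\leq\frac{p-1}p .
\]
So the absolute row sums are at most $2(p-1)$, and $P\leq2$.

(2) Put $\overline G=\PGL_2(k)$. The functions of mean zero form the Steinberg representation $\St$, of dimension $p$. Let $\Pi$ be the projection onto it. We have $U_z=\Pi U_z\Pi$, so $\cT$ preserves $\End(\St)$ and vanishes on its orthogonal complement. Also $\cT$ commutes with conjugation by $\overline G$. By Schur's lemma and a comparison of traces, $\cT\Pi=(1-1/p)\Pi$.

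The operator $\cT^0$ is the orthogonal projection onto the line spanned by the identity. It differs in norm by $(p+1)^{-1/2}$ from the orthogonal projection onto the line spanned by $\Pi$. It therefore remains to bound $\cT$ on the nontrivial constituents of $\End(\St)$.

We use the character table of $\overline G$. This group has order $p^3-p$. It consists of the identity, one class of $p^2-1$ unipotent elements $\mathsf u$, and the regular semisimple elements, which are conjugate into one of the two tori $T$. Let $\Theta$ be an irreducible character. The pair $(\Theta(1),\Theta(\mathsf u))$ is one of
\[
(1,1),\qquad(p-1,-1),\qquad(p,0),\qquad(p+1,1).
\]
On $T\setminus\{1\}$ the function $\Theta$ is, up to sign, a sum of at most two characters of $T$.

The character of $\End(\St)$ takes the values $p^2$, $0$ and $1$ on the three types of elements. So a nontrivial $\Theta$ occurs in it with multiplicity $(\Theta(1)-\Theta(\mathsf u))/p\leq1$. If it occurs, then $\cT$ acts on its component by a scalar $\lambda_\Theta$. Now $\cT$ is the average of the $\overline G$-conjugates of $\rho\mapsto U\rho U^*$, and a map $\rho\mapsto M\rho M^*$ has trace $|\tr M|^2$. Composing with the projection onto the $\Theta$-component and taking traces, we get
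\begin{equation}\label{eq:lambda}
\lambda_\Theta=\avg_{\gamma\in\overline G}\overline{\Theta(\gamma)}\,|\tr(U\sigma(\gamma))|^2,\qquad
\tr(U\sigma(\gamma))=p^{-1/2}\sum_{\substack{y\in k\\\gamma y\neq\infty}}\xi(\gamma y-y).
\end{equation}

If $\gamma$ fixes $\infty$, the trace vanishes unless $\gamma$ is a nontrivial translation, in which case it has modulus $p^{1/2}$. These elements contribute $O(1/p)$ to $\lambda_\Theta$. If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\neq0$, we substitute $u=cy+d$ and find that
\[
\gamma y-y=-\frac{\det(\gamma-u)}{cu}.
\]
Hence
\[
|\tr(U\sigma(\gamma))|^2=m(\gamma),\qquad\text{where}\quad m(\gamma)=\frac1p\Big|\sum_{u\in k^\times}\xi\Big(\frac{\det(\gamma-u)}u\Big)\Big|^2 .
\]
The formula for $m$ defines a bounded class function on all of $\overline G$, and its restriction to $T$ is $|\mathcal S|^2/p$.

There are $O(p^2)$ elements that are unipotent or fix $\infty$. Moreover $|\Theta(\gamma)|\leq2$ for $\gamma\neq1$, and $\Theta$ has mean zero. We may thus replace the squared trace in \eqref{eq:lambda} by $m(\gamma)-1$ and restrict to regular semisimple $\gamma$, with a total error of $O(1/p)$. Grouping these elements by their torus gives
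\[
\lambda_\Theta=\sum_T\frac1{2|T|}\sum_{\substack{\alpha\in T\\\alpha\neq1}}\overline{\Theta(\alpha)}\Big(\frac{|\mathcal S(\alpha)|^2}p-1\Big)+O\Big(\frac1p\Big),
\]
where $T$ runs over the split and the nonsplit torus. Since $|T|=p\mp1$, Lemma~\ref{lem:sum} yields $\lambda_\Theta\ll p^{-1/2}$.
\end{proof}

\section{The end game}\label{sec:end}

\subsection{The bound over number fields}
We now prove Proposition~\ref{prop:upper}. Put $\Xi=\Xi_{\pi_1}\Xi_{\pi_2}$. Inserting Lemma~\ref{lem:M} into \eqref{eq:In} gives
\begin{equation}\label{eq:final}
I(\fn)\ll\frac{Q^\eps}A\bigg(\Xi(\fn)+Q^{\theta-1/2}+\sum_{\substack{\fd\mid\fa\\\fd\neq1}}\Big(\Nm\fd^{2\theta-1/2}+\frac{\Nm\fd^{3/2}}Q\Big)\bigg).
\end{equation}
Since $\theta\leq1/4$, the case $\fn=1$ and \eqref{eq:drop} show that $\|\Psi\|^2\ll Q^\eps A^{-1}(1+A^{3/2}/Q)$. This is the first assertion.

Suppose now that $\fa$ is prime and $Q=A^2$. Then \eqref{eq:final} becomes
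\[
I(\fn)\ll Q^\eps A^{-1}\big(\Xi(\fn)+A^{2\theta-1/2}\big).
\]
Insert \eqref{eq:amp} into \eqref{eq:drop}, and write $r=r_\fl$ and $r'=r_{\fl'}$. The function $V$ is spherical at $\fl$ and $\fl'$ and has a unitary central character. So a pair $\fl\neq\fl'$ contributes at most $\Nm\fn^{1/2}|I(\fn)|$ with $\fn=\fl^r\fl'^{r'}$. For $\fl=\fl'$, the element $a_{\fl^r}^{-1}\kappa a_{\fl^r}$ lies in $Z(\A)Ka_{\fl^{2i}}K$ for some $0\leq i\leq r$. For a given $i$, this happens on a set of $\kappa\in K_\fl$ of measure at most $\Nm\fl^{i-r}$. Such a pair therefore contributes at most $\sum_{i\leq r}\Nm\fl^{i}|I(\fl^{2i})|$.

By \eqref{eq:Xi} we have $\Nm\fl^i\,\Xi(\fl^{2i})\ll1$ for $i\leq2$. We also have
\[
\avg_{\fl\in\mathfrak L}\Nm\fl^{r_\fl/2}\,\Xi(\fl^{r_\fl})\ll Y^{-1/2+\eps}+Y^{4\theta-1}\ll Y^{-1/2+\eps}.
\]
Here we used the mean square bound in \eqref{eq:Xi} for $r_\fl=1$, and the pointwise bound with $\theta\leq1/8$ for $r_\fl=2$. Averaging over $\fl$ and $\fl'$, and recalling that $\Nm\fn\ll Y^4$, we conclude that
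\[
\|\cA\Psi\|^2\ll Q^\eps A^{-1}\big(Y^{-1}+Y^2A^{2\theta-1/2}\big).
\]
This proves Proposition~\ref{prop:upper}, and with it Theorem~\ref{thm:field}.

\subsection{Descent to the rationals}
From here on $\chi$ is again a Dirichlet character, and $\fq$ is the ideal described in Section~\ref{sec:bc}.

\begin{proof}[Proof of Corollary~\ref{cor:nine}]
The Galois group of $F/\Q$ is $(\mathbb Z/3\mathbb Z)^2$. An unramified rational prime has a cyclic decomposition group, so it lies below $3$ or $9$ primes of equal norm. Let $\fa$ be the product of two thirds of the primes above each rational prime that divides $\Nm\fq$. Then $A=Q^{2/3}$, and the first assertion follows from Theorem~\ref{thm:field}(1). Cubic base change preserves cuspidality, so the second follows from \eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By enlarging $C$, we may assume that $q>2D$. Let $d_1\neq d_2$ be discriminants as in the theorem with $\chi_{d_1}(q)=\chi_{d_2}(q)$. Then $q$ splits in $F=\Q(\sqrt{d_1d_2})$. This field ramifies at a prime dividing $d_1d_2$, which does not divide $N$. So the base changes of $f$ and $g$ are cuspidal. Theorem~\ref{thm:field}(2) with $Q=q^2$, together with \eqref{eq:factor}, gives
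\[
|L(1/2,f\otimes g\otimes\chi\chi_{d_1})\,L(1/2,f\otimes g\otimes\chi\chi_{d_2})|\leq\big(Cq^{3/4-3/128+\eps}\big)^2 .
\]
There are finitely many pairs $(d_1,d_2)$, so one constant $C$ serves for all of them. Hence there is at most one exception with $\chi_d(q)=1$, and at most one with $\chi_d(q)=-1$.
\end{proof}

For Theorem~\ref{thm:weyl} we need to find a large coset of quadratic characters inside any dense set of discriminants. The next lemma does this by combining Tur\'an's variance estimate with the box argument of Erd\H{o}s \cite{Er}.

\begin{lemma}\label{lem:box}
Let $j\geq1$ and $\delta>0$, and let $D$ be large in terms of $j$, $\delta$ and $N$. Let $\mathcal D$ be a set of at least $\delta D$ nonzero integers in $[-D,D]$. Then there are an integer $m$ and $2j$ distinct primes $p_{i,0},p_{i,1}$ $(1\leq i\leq j)$, all congruent to $1$ modulo $4$ and coprime to $N$, such that
\[
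mp_{1,e_1}\cdots p_{j,e_j}\in\mathcal D\qquad\text{for all }(e_1,\dots,e_j)\in\{0,1\}^j .
\]
\end{lemma}

\begin{proof}
Let $M$ be large in terms of $j$ and $\delta$. By a \emph{block} we mean the set of primes congruent to $1$ modulo $4$ in an interval $(2^a,2^{a+1}]$. We use only blocks that have at least $M$ elements and satisfy $2^a>N$. Choose disjoint finite unions of blocks $\mathcal P_1,\dots,\mathcal P_j$ with
\[
H_i=\sum_{p\in\mathcal P_i}\frac1p\geq M .
\]
Let $\Omega_i(d)$ be the number of primes in $\mathcal P_i$ that divide $d$. For large $D$, expanding the square gives $\sum_{0<|d|\leq D}(\Omega_i(d)-H_i)^2\ll DH_i$. So all but $O(jD/M)$ of these integers satisfy $\Omega_i(d)\geq H_i/2$ for every $i$. Hence
\[
\sum_{d\in\mathcal D}\Omega_1(d)\cdots\Omega_j(d)\geq2^{-j-1}\delta D\,H_1\cdots H_j .
\]

The left side counts the tuples $(m,p_1,\dots,p_j)$ with $p_i\in\mathcal P_i$ and $mp_1\cdots p_j\in\mathcal D$. Split both sides according to the blocks that contain the $p_i$. We find blocks $\mathcal B_i\subseteq\mathcal P_i\cap(X_i,2X_i]$ for which the number of such tuples with $p_i\in\mathcal B_i$ is at least
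\[
2^{-2j-1}\delta\,\frac D{X_1\cdots X_j}\,|\mathcal B_1|\cdots|\mathcal B_j| .
\]
There are at most $2D/(X_1\cdots X_j)$ values of $m$. So for some $m$, the set of $(p_1,\dots,p_j)$ with $mp_1\cdots p_j\in\mathcal D$ has density at least $\delta'=4^{-j-1}\delta$ in $\mathcal B_1\times\dots\times\mathcal B_j$.

Apply the Cauchy--Schwarz inequality once in each coordinate. It shows that all $2^j$ products lie in $\mathcal D$ for a proportion at least $(\delta')^{2^j}$ of the choices of pairs $(p_{i,0},p_{i,1})\in\mathcal B_i^2$. The choices with $p_{i,0}=p_{i,1}$ for some $i$ form a proportion at most $j/M$, which is smaller when $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Choose $j\geq2$ so that $n=2^j$ satisfies $1/n\leq\eps$, and let $D$ be as large as Lemma~\ref{lem:box} requires. By a \emph{cube} we mean a set of $n$ fundamental discriminants in $[-D,D]$ of the form described in that lemma. There are finitely many cubes. It suffices to show that every cube $\mathcal C$ satisfies
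\begin{equation}\label{eq:cube}
\prod_{d\in\mathcal C}|L(1/2,f\otimes g\otimes\chi\chi_d)|^{1/n}\leq Cq^{2/3+\eps},
\end{equation}
with $C$ independent of $\chi$. Indeed, the set of exceptions then contains no cube, and so it has fewer than $\delta D$ elements.

Fix a cube and a member $d_0$ of it, and put
\[
F=\Q\big(\sqrt{p_{1,0}p_{1,1}},\dots,\sqrt{p_{j,0}p_{j,1}}\big).
\]
This field has degree $n$, and the characters $\chi_d$ with $d\in\mathcal C$ form the coset $\chi_{d_0}\widehat F$. Adjoin the square roots one at a time. The $i$-th step ramifies above $p_{i,0}$, which does not divide $N$. So the base changes of $f$ and $g$ to $F$ are cuspidal, and \eqref{eq:factor} applies with $\chi'=\chi\chi_{d_0}$.

An unramified rational prime lies below $n$ or $n/2$ primes of $F$ of equal norm. Put $\vartheta=2\lceil n/3\rceil/n$, so that $\vartheta\leq1$ and $2/3\leq\vartheta\leq2/3+2/n$. Let $\fa$ be the product of a proportion $\vartheta$ of the primes above each rational prime that divides $\Nm\fq$. Then $A=Q^\vartheta$, and Theorem~\ref{thm:field}(1) gives
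\[
\prod_{d\in\mathcal C}|L(1/2,f\otimes g\otimes\chi\chi_d)|\ll Q^{\eps/2}\big(Q^{1-\vartheta/2}+Q^{1/2+\vartheta/4}\big)\ll Q^{2/3+1/(2n)+\eps/2}.
\]
Since $Q\leq q^n$ and $1/n\leq\eps$, this proves \eqref{eq:cube} and hence the theorem.
\end{proof}

\begin{thebibliography}{BJN}

\bibitem[BR]{BR} J.~Bernstein and A.~Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. (2) \textbf{172} (2010), 1679--1718.

\bibitem[BB]{BB} V.~Blomer and F.~Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. (2) \textbf{174} (2011), 581--605.

\bibitem[BH]{BH} V.~Blomer and G.~Harcos, \emph{Hybrid bounds for twisted $L$-functions}, J. Reine Angew. Math. \textbf{621} (2008), 53--79.

\bibitem[BJN]{BJN} V.~Blomer, S.~Jana and P.~D.~Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. \textbf{172} (2023), 1173--1234.

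\bibitem[BM]{BM} V.~Blomer and D.~Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 561--605.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{52} (1980), 137--252.

\bibitem[DLS]{DLS} D.~Dong, X.~Li and W.~Sawin, \emph{Improved estimates for polynomial Roth type theorems in finite fields}, J. Anal. Math. \textbf{141} (2020), 689--705.

\bibitem[DFI]{DFI} W.~Duke, J.~B.~Friedlander and H.~Iwaniec, \emph{Bounds for automorphic $L$-functions. II}, Invent. Math. \textbf{115} (1994), 219--239.

\bibitem[Er]{Er} P.~Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{Forms of $\GL(2)$ from the analytic point of view}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979, 213--251.

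\bibitem[Gh]{Gh} A.~Ghosh, \emph{Subconvexity for $\GL(1)$ twists of Rankin--Selberg $L$-functions}, arXiv:2303.09646.

\bibitem[HM]{HM} G.~Harcos and P.~Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. \textbf{163} (2006), 581--655.

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem[HY]{HY} P.~Humphries and L.~Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[Ka]{Ka} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, Princeton Univ. Press, 1990.

\bibitem[Kh]{Kh} R.~Khan, \emph{On subconvexity bounds for twisted $L$-functions}, arXiv:2006.05984.

\bibitem[L]{L} R.~P.~Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud. \textbf{96}, Princeton Univ. Press, 1980.

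\bibitem[MZ]{MZ} X.~Miao and H.~Zhang, \emph{The Weyl bound for triple product $L$-functions in the cubic level}, preprint, 2025.

\bibitem[MV]{MV} P.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{111} (2010), 171--271.

\bibitem[Mo]{Mo} A.~Montanaro, \emph{Weak multiplicativity for random quantum channels}, Comm. Math. Phys. \textbf{319} (2013), 535--555.

\bibitem[PY]{PY} I.~Petrow and M.~P.~Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. (2) \textbf{192} (2020), 437--486.

\bibitem[S]{S} Q.~Sun, \emph{Bounds for $\GL_2\times\GL_2$ $L$-functions in the depth aspect}, Manuscripta Math. \textbf{174} (2024), 429--451.

\bibitem[V]{V} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

\bibitem[Y]{Y} L.~Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess bound}, arXiv:2305.10719.

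\bibitem[Z]{Z} T.~Zhu, \emph{Subconvexity for $\GL_2\times\GL_2$ $L$-functions in the depth aspect}, arXiv:2502.18727.

\end{thebibliography}
\end{document}
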